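\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Var}{\mathsf{Var}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\rev}{\mathsf{Rev}}
\newcommand{\lvcg}{\mathsf{LVCG}}
\newcommand{\sur}{\mathsf{Sur}}
\newcommand{\core}{\mathsf{Core}}
\newcommand{\tail}{\mathsf{Tail}}

\title{100\% Revenue with Constant Enhanced Competition\\ in Combinatorial Auctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How many bidders does a simple auction need in order to earn as much as the optimal auction earns from $n$ bidders? For additive bidders and $m$ independent items, Cai and Saxena [EC, 2021] proved that $O(n/\epsilon)$ bidders give a $(1-\epsilon)$-fraction of this revenue. For unit-demand and other non-additive bidders, the known bounds grow at least linearly with $m$.

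We prove that $O(n)$ bidders give the \emph{entire} optimal revenue whenever the value of a bundle is a monotone norm of independent item values. This includes unit-demand bidders and bidders who are additive subject to any downward-closed constraint. For regular items, one prior-independent auction works for every norm and every $m$: run VCG on a random number of the bidders, and allow at most $20n$ of them to win. For arbitrary distributions, it suffices to add a round of posted prices.

We also prove two lower bounds for universally truthful auctions. First, $\Omega(n)$ additional bidders are necessary. Second, for general submodular valuations over independent items, no bounded number of bidders suffices, even when $n=2$ and $m=3$.
\end{abstract}

\section{Introduction}\label{sec:intro}

A seller with one item gains more from an extra bidder than from an optimal auction. This is the theorem of Bulow and Klemperer \cite{BK96}: when values are i.i.d.\ and regular, the second price auction with $n+1$ bidders earns at least the optimal revenue with $n$ bidders. Such a theorem is even more desirable for $m$ items, where optimal auctions are randomized and intractable, and where the guarantees for simple auctions lose a constant factor \cite{BILW14,Yao15,CDW16,CZ17}.

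The literature on \emph{enhanced competition} looks for this multi-item theorem. Ideally, a simple auction would recover all of the optimal revenue, the number of bidders needed would not depend on $m$, and the bidders could have combinatorial preferences. The VCG auction cannot do this. With additive bidders and $m\gg n$, it needs $\Theta(n\log\frac mn)$ bidders \cite{FFR18,BW19}. With unit-demand bidders it may earn nothing until there are more bidders than items.

Cai and Saxena \cite{CS21} removed the dependence on $m$ for additive bidders by allowing entry fees. They obtain a $(1-\epsilon)$-fraction of the optimal revenue with $O(n/\epsilon)$ bidders. Their result leaves open whether the loss of $\epsilon$ is necessary, and whether anything similar holds when items are substitutes. We answer the two questions together.

\subsection{Our Results}

Each bidder has an independent value for each item, and the bidders are i.i.d. Under a \emph{norm valuation}, the value of a bundle is a fixed monotone norm of the values of the items in it. The $\ell_1$ norm gives additive bidders and the $\ell_\infty$ norm gives unit-demand bidders. The class also contains the valuations that are additive subject to a matroid or any other downward-closed constraint, which are those studied in \cite{EFFTW17}. More generally, it contains every XOS function whose items are scaled by independent private multipliers. Our benchmark is the optimal randomized, Bayesian truthful auction.

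\begin{theorem}[Informal]\label{thm:regular}
Consider bidders with a norm valuation over $m$ independent regular items. The following auction with $O(n)$ bidders earns at least the optimal revenue with $n$ bidders: admit a random number of bidders, and run VCG over the allocations that have at most $20n$ winners.
\end{theorem}

The auction depends only on $n$. It uses no reserve prices, no entry fees and no information about the distributions. It is \emph{universally truthful}, meaning that truthful bidding is a dominant strategy for every outcome of its coin flips.

Without regularity, some knowledge of the prior is needed even for one item (see \cite{CS21}). A round of item prices is enough.

\begin{theorem}[Informal]\label{thm:general}
Consider bidders with a norm valuation over $m$ independent items with arbitrary distributions. The following auction with $O(n)$ bidders earns at least the optimal revenue with $n$ bidders: offer items at posted prices to $8n$ bidders, and sell what is left by the auction of Theorem~\ref{thm:regular}.
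\end{theorem}

Our last theorem shows that the number of additional bidders has the right order, and that some restriction on the valuations is needed. In the more general model of valuations \emph{over independent items} \cite{RW15,CZ17}, the private information about an item may be an arbitrary object instead of one number.

\begin{theorem}[Informal]\label{thm:lower}
The following hold even if the auction may depend on the prior.
\begin{enumerate}
\item For unit-demand bidders and regular items, universally truthful auctions may need more than $1.04n$ bidders to match the optimal revenue with $n$ bidders.
\item For every $N$, there are submodular valuations over three independent items for which no universally truthful auction with $N$ bidders matches the optimal revenue with two bidders.
\end{enumerate}
\end{theorem}

Simple auctions do give a constant approximation in the setting of the second part \cite{CZ17}. Exact enhanced competition therefore does not follow from approximation.

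We have not optimized constants. The auction of Theorem~\ref{thm:regular} needs a pool of $10^5n$ bidders, of whom it admits fewer than $172n$ in expectation. Like VCG, it solves a welfare maximization problem that is intractable in general. Appendix~\ref{app:special} gives a deterministic polynomial-time version for unit-demand bidders. It also gives a polynomial-time version for all matroid constraints that is truthful in expectation.

\subsection{Related Work}

\paragraph{Additive bidders.}
Eden et al.\ \cite{EFFTW17} proved that VCG matches the optimal revenue for regular items with $n+2m-2$ additional bidders. The tight bound is $\Theta(n\log(2+\frac mn))$ for $n\le m$ and $\Theta(\sqrt{nm})$ for $n\ge m\ge2$ \cite{FFR18,BW19,DRWX24}. Bounds that do not depend on $m$ were obtained for a $(1-\epsilon)$-fraction of the revenue in \cite{FFR18} for $n=1$, and in \cite{CS21} for all $n$.

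Two recent papers obtain the full revenue in special cases. Beyhaghi et al.\ \cite{BCFLW25} show that VCG needs $\Theta(n/\alpha)$ additional bidders for $\alpha$-strongly regular items. Huang \cite{Hua26} shows that, for $n=1$ and regular items, a second price auction for the grand bundle needs only one additional bidder. Both have much better constants than ours where they apply. Huang also shows that, without regularity, the better of selling separately and bundling needs $\Omega(\log m)$ bidders when $n=1$.

\paragraph{Non-additive bidders.}
Roughgarden, Talgam-Cohen, and Yan \cite{RTY20} prove that, for unit-demand bidders, VCG with $m$ additional bidders matches the best deterministic dominant-strategy auction. They also obtain prior-independent approximations by limiting the supply of VCG. Our limit on the number of winners extends this idea, and it coincides with a supply limit for unit-demand bidders. For downward-closed constraints, the bound of \cite{EFFTW17} is their additive bound plus $m-1$.

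\paragraph{Approximately optimal auctions.}
We use the core-tail decomposition of \cite{LY13,BILW14}, and we treat the tail by the ``favorite item'' argument of \cite{CDW16}. Pricing an item by its expected contribution to the welfare of XOS bidders is an idea of Feldman, Gravin, and Lucier \cite{FGL15}. Our lower bounds build on the gaps between lotteries and deterministic prices found in \cite{CMS15,HN19}.

\subsection{Our Techniques}

We do not analyze individual VCG payments. If $N$ bidders are admitted with probability proportional to $\frac1{N(N-1)}$, the expected revenue telescopes into a difference of two welfare terms. It then suffices to find a good allocation in a small market, and to bound the welfare of a few winners in a large one.

To avoid losing an $\epsilon$, we construct item prices whose sum appears with coefficient exactly $1$ both in an upper bound on the optimal revenue and in a lower bound on our revenue. Every lossy estimate is applied only to the surplus above these prices. A constant factor more bidders pays for those losses.

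\section{Technical Overview}\label{sec:overview}

\subsection{The \cite{CS21} Argument and Its Limits}

For one item, the highest of $n$ values is either the highest of $n'$ values, which happens with probability $n/n'$, or is at most the second highest. Cai and Saxena apply this observation to suitable virtual values. They conclude that either VCG with $n'$ bidders is within a factor $1-\epsilon$ of the optimum, or their benchmark grows so much that a constant approximation to it suffices.

The first case cannot give the full revenue. Moreover, the argument uses that VCG is a separate second price auction for each item. For non-additive bidders this is false, and VCG revenue can even fall when a bidder is added.

\subsection{Our Approach}

Let $W_k(N)$ be the expected optimal welfare of $N$ bidders when at most $k$ may win, and suppose for now that it is finite. VCG with this limit earns $N\cdot W_k(N-1)-(N-1)\cdot W_k(N)$. Averaging over $k<N\le L$ with our weights gives
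\[
\frac{L\cdot W_k(k)-k\cdot W_k(L)}{L-k}.
\]
We split the welfare into three parts, which behave differently in this expression.

\paragraph{The base.}
We find prices $b_j$ such that $2n$ bidders generate expected welfare at least $b_j$ from each item $j$, even if none of their values is unusually high. This part is the same in both markets, so it passes to the revenue in full.

\paragraph{The tail.}
Rare high values contribute welfare that is nearly proportional to the number of bidders. Their contributions to the two terms cancel, up to an error that is small compared with the revenue from posting high prices.

\paragraph{The core.}
What remains is the surplus of ordinary values above $b$. After suitable further prices are subtracted, a bidder's share of it has small variance. Choosing the best $k$ out of $L$ bidders then gains only a factor of about $\sqrt{L/k}$, while the term $W_k(L)$ has relative weight $k/L$. So most of the core also passes to the revenue.

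\medskip
Finally, we show that the optimal auction with $n$ bidders earns at most the base, a small fraction of the core of $8n$ bidders, and a small fraction of the tail revenue of $8n$ bidders. For regular items the core is larger than the tail revenue. For other items we collect the tail revenue with posted prices.

\subsection{Organization}

Section~\ref{sec:prelim} defines the model and the auctions. Section~\ref{sec:main} proves Theorems~\ref{thm:regular} and~\ref{thm:general}, except for the analysis of VCG, which is in Section~\ref{sec:vcg}. Section~\ref{sec:lower} proves Theorem~\ref{thm:lower}.

\section{Preliminaries}\label{sec:prelim}

We write $M=[m]$ for the set of items, $x^+=\max(x,0)$, and $b(S)=\sum_{j\in S}b_j$. An \emph{entry} is a pair $(i,j)$ of a bidder and an item. We think of bidders as rows and of items as columns.

\subsection{Probability Theory}

The value of item $j$ has a distribution $\D_j$ on $\R_+$, and $\D=\prod_j\D_j$. For $q\in(0,1)$, let $x_j(q)=\sup\{p:\Pr(v_j\ge p)\ge q\}$. We generate the values as $v_{ij}=x_j(q_{ij})$, where the \emph{quantiles} $q_{ij}$ are independent and uniform. The function $x_j$ is non-increasing, and
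\begin{equation}\label{eq:quantile}
q\le\Pr(v_j\ge p)\ \Rightarrow\ x_j(q)\ge p,
\qquad
q>\Pr(v_j>p)\ \Rightarrow\ x_j(q)\le p.
\end{equation}
The distribution $\D_j$ is \emph{regular} if $q\cdot x_j(q)$ is concave. Atoms and infinite means are allowed. We assume that $\sup_p p\Pr(v_j\ge p)<\infty$. This holds for regular distributions, and when it fails a single posted price earns arbitrarily much.

\begin{fact}[Efron--Stein; see {\cite[Theorem 3.1]{BLM13}}]\label{fact:es}
Let $h,h_1,\dots,h_m$ be bounded functions of $m$ independent random variables, where $h_j$ does not depend on the $j$th variable. Then $\Var(h)\le\sum_j\E[(h-h_j)^2]$.
\end{fact}

\subsection{Auction Design Theory}

\paragraph{Norm valuations.}
Fix a compact set $\A\subseteq[0,1]^m$ of \emph{clauses} that contains every unit vector $e_j$. A bidder with item values $v$ has value
\[
\val(v,S)=\max_{\alpha\in\A}\sum_{j\in S}\alpha_jv_j
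\]
for the bundle $S$. In particular, $\val(v,\{j\})=v_j$. Every monotone norm has this form once the items are scaled so that $\|e_j\|=1$: take $\A$ to be the non-negative part of the dual unit ball. For a downward-closed constraint, $\A$ consists of the indicator vectors of the feasible sets. (Items that lie in no feasible set can be discarded.)

The optimal welfare of a profile $v=(v_1,\dots,v_N)$ from the items in $S$ is
\[
W(v;S)=\max_{\alpha_1,\dots,\alpha_N\in\A}\ \sum_{j\in S}\max_i\alpha_{ij}v_{ij}.
\]
We write $W_k(v;S)$ for the optimal welfare when at most $k$ bidders may receive items.

\paragraph{Truthfulness and revenue.}
An auction is \emph{Bayesian truthful} if, when the others report truthfully, a truthful report maximizes each bidder's expected utility and makes it non-negative. Let $\rev(n)$ be the supremum of the expected revenues of such auctions with $n$ bidders drawn independently from $\D$. An auction is \emph{universally truthful} if it is a distribution over deterministic auctions in which truthful reporting is a dominant strategy and never gives negative utility.

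\begin{fact}[\cite{Mye81}]\label{fact:myerson}
Let $y\ge0$ be a random variable and let $I\subseteq\R_+$ be measurable. Suppose that $\pi:I\to[0,1]$ and $u:I\to\R_+$ satisfy $u(z')\ge u(z)+\pi(z)(z'-z)$ for all $z,z'\in I$. Then
\[
\E\big[(\pi(y)y-u(y))\cdot\one(y\in I)\big]\le\sup_{p>0}p\Pr(y\ge p).
\]
\end{fact}

This is the optimality of posted prices for one item and one bidder. It is applied to the menu that offers probability $\pi(z)$ at price $\pi(z)z-u(z)$, for those $z\in I$ where this price is non-negative.

\paragraph{Limited VCG.}
Set $k=20n$ and $L=5000k=10^5n$. The \emph{limited VCG auction} sells a set $S$ of items to $L$ bidders as follows.
\begin{enumerate}
\item Draw $N\in\{k+1,\dots,L\}$ with probability $\frac{kL}{L-k}\cdot\frac1{N(N-1)}$, and admit the first $N$ bidders. Let $v$ be their reports.
\item Choose an allocation $(S_1,\dots,S_N)$ with at most $k$ winners that attains $W_k(v;S)$.
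\item Charge bidder $i$ the VCG payment $W_k(v_{-i};S)-W_k(v;S)+\val(v_i,S_i)$.
\end{enumerate}
For each $N$ this is VCG over a fixed set of allocations, so it is universally truthful. We denote its expected revenue by $\lvcg(S)$.

\paragraph{Posted prices.}
A \emph{posted price round} is given by a price and a probability for each item. The bidders arrive one at a time. Each unsold item is shown to the current bidder independently with its probability, and she may buy at most one of the items shown. She buys when indifferent. This is also universally truthful.

\section{Proof of Main Result}\label{sec:main}

\begin{theorem}[Formal statement of Theorems~\ref{thm:regular} and~\ref{thm:general}]\label{thm:main}
Fix any $n$, $m$, $\A$ and $\D$.
\begin{enumerate}
\item If every $\D_j$ is regular, then $\lvcg(M)\ge\rev(n)$.
\item In general, some posted price round with $8n$ bidders, followed by the limited VCG auction for the unsold items with $L$ other bidders, has expected revenue at least $\rev(n)$.
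\end{enumerate}
\end{theorem}

Throughout the proof we use the parameters
\[
K=8n,\qquad \theta=\frac1K,\qquad \eta=\frac1{50},\qquad \sigma=\frac\eta K.
\]
We first define the base prices. A \emph{low bidder} is one whose quantiles are independent and uniform on $(\theta,1)$.

\begin{lemma}\label{lem:prices}
There are prices $b_j\in[0,x_j(\theta)]$ with the following properties.
\begin{enumerate}
\item There is a randomized rule that assigns clauses $\alpha_i$ to $2n$ independent low bidders, given their values $v_i$, so that $\E[\max_i\alpha_{ij}v_{ij}]\ge b_j$ for every $j$.
\item Draw $n$ bidders from $\D$, and let $R=\{j:q_{ij}>\theta\text{ for all }i\in[n]\}$. Then $\E[W(v;R)]=\E[b(R)]$.
\end{enumerate}
\end{lemma}

Next we separate the core from the tail. Let $\tau\ge0$ be the smallest number such that $\sum_j\min(\sigma,\Pr(v_j>b_j+\tau))\le\eta$. It exists because this sum is right-continuous in $\tau$ and tends to $0$. Choose numbers $s_j$ with
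\begin{equation}\label{eq:cutoffs}
\min\big(\sigma,\Pr(v_j>b_j+\tau)\big)\le s_j\le\min\big(\sigma,\Pr(v_j\ge b_j+\tau)\big)
\end{equation}
so that $\sum_js_j\le\eta$, with equality if $\tau>0$. This is possible because, when $\tau>0$, the upper bounds in \eqref{eq:cutoffs} sum to at least $\eta$ by the minimality of $\tau$.

Entry $(i,j)$ is \emph{in the tail} if $q_{ij}<s_j$. Define its \emph{tail value} $y_{ij}$ and its \emph{core value} $c_{ij}$ by
\[
(y_{ij},c_{ij})=
\begin{cases}
\big(v_{ij}-b_j,\ x_j(q'_{ij})\big)&\text{if $(i,j)$ is in the tail,}\\
(0,\ v_{ij})&\text{otherwise,}
\end{cases}
\]
where $q'_{ij}$ is a fresh uniform sample from $(s_j,1)$. The quantile that produces $c_{ij}$ is uniform on $(s_j,1)$ and independent of $y_{ij}$. Hence \emph{the matrices $c$ and $y$ are independent}, and each has independent entries. We also have $c_{ij}\le v_{ij}$. Since $v_{ij}-y_{ij}$ equals either $b_j$ or $c_{ij}$,
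\begin{equation}\label{eq:split}
a\cdot(v_{ij}-y_{ij})\le b_j+(a\cdot c_{ij}-b_j)^+\qquad\text{for all }a\in[0,1].
\end{equation}

The \emph{surplus} of core vectors $c_1,\dots,c_N$ on a set $S$ is
\[
\sur(c_1,\dots,c_N;S)=\max_{\alpha_1,\dots,\alpha_N\in\A}\ \sum_{j\in S}\Big(\max_i\alpha_{ij}c_{ij}-b_j\Big)^+.
\]
The \emph{contribution} of item $j$ is the $j$th term under a fixed choice of optimal clauses. Let $\rho_j=\sup_{p>0}p\Pr(y_{ij}\ge p)$ and $\rho=\sum_j\rho_j$, and define
\[
\core(S)=\E[\sur(c_1,\dots,c_K;S)],\qquad \core=\core(M),\qquad \tail=K\rho.
\]
Theorem~\ref{thm:main} follows from four lemmas. The first two bound the optimal revenue and our revenue in terms of the same quantities.

\begin{lemma}\label{lem:benchmark}
$\rev(n)\le b(M)+0.32\cdot\core+0.13\cdot\tail$.
\end{lemma}

\begin{lemma}\label{lem:vcg}
For every $S\subseteq M$, we have $\lvcg(S)\ge b(S)+0.82\cdot\core(S)-0.37\cdot\tail$.
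\end{lemma}

The other two account for the term $\tail$.

\begin{lemma}\label{lem:regular}
If every $\D_j$ is regular, then $\core\ge\tail$.
\end{lemma}

\begin{lemma}\label{lem:posted}
There is a posted price round with $K$ bidders such that, if $S$ is the set of unsold items, its expected revenue is at least $\E[b(M\setminus S)]+0.86\cdot\tail$, and $\E[\core(S)]\ge0.98\cdot\core$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemmas~\ref{lem:benchmark} and~\ref{lem:vcg} give $\lvcg(M)-\rev(n)\ge\frac12(\core-\tail)$. The first part now follows from Lemma~\ref{lem:regular}.

For the second part, use the round of Lemma~\ref{lem:posted}. The set $S$ is independent of the other $L$ bidders. By Lemma~\ref{lem:vcg}, the total revenue is at least $b(M)+0.8\cdot\core+0.49\cdot\tail$. This is at least $\rev(n)$ by Lemma~\ref{lem:benchmark}.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:prices}}

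\begin{proof}
Let $\gamma=(1-\theta)^n\ge7/8$. Draw $n$ low bidders $v$. Independently, draw a set $R$ that contains each item independently with probability $\gamma$. Give the bidders clauses that attain $W(v;R)$, let $a_j=\max_i\alpha_{ij}v_{ij}$, and define
\[
b_j=\E[a_j\mid j\in R].
\]
Then $0\le b_j\le x_j(\theta)$ and $\E[W(v;R)]=\gamma\cdot b(M)=\E[b(R)]$. In the second part of the lemma, the set $R$ and the columns in $R$ have the same joint distribution as they have here. This proves the second part.

For the first part, draw independent uniform $\xi_j\in[0,1]$, and put $R=\{j:\xi_j\le\gamma\}$ and $R'=\{j:\xi_j\ge1-\gamma\}$. Run the experiment above on the first $n$ bidders with $R$, and on the other $n$ bidders with $R'$. Call the results $a_j$ and $a'_j$.

Since $\gamma\ge1/2$, the distribution of $R$ given $\xi_j\le1/2$ is its distribution given $j\in R$. Hence $\E[a_j\mid\xi_j\le1/2]=b_j$. In the same way, $\E[a'_j\mid\xi_j>1/2]=b_j$. It follows that $\E[\max(a_j,a'_j)]\ge b_j$.
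\end{proof}

\subsection{Proof of Lemma~\ref{lem:benchmark}}

We begin with some properties of the cutoffs, which are also used in Section~\ref{sec:vcg}. Call item $j$ \emph{heavy} if $s_j=\sigma$, and \emph{light} otherwise.

\begin{lemma}\label{lem:cutoffs}
The following hold.
\begin{enumerate}
\item Tail values are non-negative, and $\tau\le\rho/\eta$.
\item If $j$ is light, then $c_{ij}\le b_j+\tau$. If $j$ is heavy, then $c_{ij}\le b_j+\rho_j/\sigma$.
\item For every entry $(i,j)$ and every set $C$ of other entries,
\[
\E\big[y_{ij}\cdot\one\big(y_{i'j'}\ge y_{ij}\text{ for some }(i',j')\in C\big)\big]\le s_j\sum_{(i',j')\in C}\rho_{j'}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:quantile} and \eqref{eq:cutoffs}, every entry in the tail has $y_{ij}\ge\tau\ge0$. So $\rho_j\ge s_j\tau$, and summing gives $\rho\ge\eta\tau$.

If $j$ is light, then $s_j\ge\Pr(v_j>b_j+\tau)$, and \eqref{eq:quantile} gives $c_{ij}\le b_j+\tau$ almost surely. If $j$ is heavy, then $c_{ij}\le x_j(\sigma)$. Also $y_{ij}\ge x_j(\sigma)-b_j$ with probability at least $\sigma$, so $x_j(\sigma)-b_j\le\rho_j/\sigma$.

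For the last part, condition on $y_{ij}=z>0$. By a union bound, the event has probability at most $\sum_{(i',j')\in C}\rho_{j'}/z$. Multiply by $z$ and use $\Pr(y_{ij}>0)\le s_j$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:benchmark}]
Fix a Bayesian truthful auction with $n$ bidders. When bidder $i$ reports $v_i$ and receives $S_i$, let $\alpha_i$ be a clause that attains $\val(v_i,S_i)$, and put $z_{ij}=\alpha_{ij}\one(j\in S_i)$. Let $\pi_i(v_i)=\E[z_i\mid v_i]$, and let $u_i(v_i)\ge0$ be her expected utility. Her expected payment is $\pi_i(v_i)\cdot v_i-u_i(v_i)$. Any other type $v'_i$ values $S_i$ at $z_i\cdot v'_i$ or more, so truthfulness gives
\begin{equation}\label{eq:ic}
u_i(v'_i)\ge u_i(v_i)+\pi_i(v_i)\cdot(v'_i-v_i).
\end{equation}
The expected revenue equals
\begin{equation}\label{eq:two}
\E\Big[\sum_{i,j}z_{ij}(v_{ij}-y_{ij})\Big]+\sum_{i=1}^n\E\big[\pi_i(v_i)\cdot y_i-u_i(v_i)\big].
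\end{equation}

\paragraph{Bounding the first term.}
Let $R$ be as in the second part of Lemma~\ref{lem:prices}. The items in $R$ account for at most $W(v;R)$. By \eqref{eq:split}, the other items account for at most $b(M\setminus R)+\sur(c_1,\dots,c_n;M\setminus R)$. So the first term is at most $b(M)+\Delta$, where
\[
\Delta=\E[\sur(c_1,\dots,c_n;M\setminus R)].
\]

To bound $\Delta$, divide $K$ bidders into eight groups of $n$. Let $R^g$ be the set $R$ of group $g$. Let $\chi^g_j$ be the contribution of item $j$ to the surplus of group $g$ on $M\setminus R^g$, with $\chi^g_j=0$ for $j\in R^g$. If every group keeps its clauses, we get
\[
\sur(c_1,\dots,c_K;M)\ge\sum_j\sum_{g=1}^8\chi^g_j\cdot\one\big(j\in R^{g'}\text{ for all }g'\ne g\big),
\]
because at most one term of the inner sum is non-zero. The groups are independent, and $\Pr(j\in R^{g'})\ge7/8$. Therefore $\core\ge8(7/8)^7\Delta$, which gives $\Delta\le0.32\cdot\core$.

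\paragraph{Bounding the second term.}
Fix a bidder $i$. If $y_i\ne0$, her \emph{favorite} item is the smallest $j$ that maximizes $y_{ij}$. If $y_i=0$, she has no favorite. As $u_i\ge0$ and $\pi_{ij}\le1$,
\[
\pi_i\cdot y_i-u_i\le\sum_j(\pi_{ij}y_{ij}-u_i)\one(j\text{ is the favorite})+\sum_jy_{ij}\one(j\text{ is not the favorite}).
\]
By Lemma~\ref{lem:cutoffs}, the last sum has expectation at most $\sum_js_j\rho\le\eta\rho$.

For the $j$th term of the other sum, condition on the bidder's quantiles for all items other than $j$. Whether $j$ is the favorite now depends only on $y_{ij}$. When it is, $v_{ij}=b_j+y_{ij}$. So \eqref{eq:ic} is the hypothesis of Fact~\ref{fact:myerson}, and the term has expectation at most $\rho_j$.

The second term of \eqref{eq:two} is therefore at most $n(1+\eta)\rho\le0.13\cdot\tail$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:regular}}

\begin{proof}
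Consider an item with $\rho_j>0$. The function $G(q)=q(x_j(q)-b_j)$ is concave, and it is non-negative on $(0,\theta]$ because $b_j\le x_j(\theta)$. If $p>0$ and $\Pr(y_{ij}\ge p)=q_0$, then $q_0\le s_j$ and $G(q')\ge q'p$ for all $q'<q_0$. Hence $\sup_{q'<s_j}G(q')\ge\rho_j$.

For $q'<s_j\le q\le4s_j$, concavity and $4s_j\le4\eta\theta$ give
\[
G(q)\ge\frac{\theta-q}{\theta-q'}\,G(q')\ge(1-4\eta)\,G(q').
\]
So $x_j(q)-b_j\ge0.92\rho_j/q$ on $[s_j,4s_j]$.

Now draw $K$ core vectors. Call entry $(i,j)$ \emph{good} if $\rho_j>0$ and the quantile that produces $c_{ij}$ is at most $4s_j$. This has probability at most $3s_j/(1-s_j)\le4s_j$. The quantile has density at least $1$ on $(s_j,1)$, so
\[
\E\big[(c_{ij}-b_j)\cdot\one((i,j)\text{ is good})\big]\ge0.92\ln4\cdot\rho_j.
\]
Independently of this entry, no other entry of its row or column is good with probability at least $1-4\eta-4K\sigma=0.84$. Whenever a good entry $(i,j)$ is the only one in its row and its column, give bidder $i$ the clause $e_j$. This shows that $\core\ge0.84\cdot0.92\ln4\cdot K\rho\ge\tail$.
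\end{proof}

\subsection{Proof of Lemma~\ref{lem:posted}}

\begin{proof}
Items with $\rho_j=0$ are never shown. For each other item, choose $d_j>0$ such that $g_j=\Pr(y_{ij}\ge d_j)$ satisfies $d_jg_j\ge0.9\rho_j$. Note that $g_j\le s_j$. Post the price $b_j+d_j$, and show the item with probability $g_j/\Pr(v_j\ge b_j+d_j)$, which is at most $1$.

Toss all coins in advance. Call $(i,j)$ \emph{active} if its coin says to show the item and $v_{ij}\ge b_j+d_j$. Entries are active independently, with probability $g_j$ in column $j$. If $(i,j)$ is the only active entry in its row and its column, then bidder $i$ buys item $j$. This has probability at least $g_j(1-\eta-K\sigma)=0.96g_j$. So the expected revenue is at least
\[
\E[b(M\setminus S)]+0.96K\sum_jd_jg_j\ge\E[b(M\setminus S)]+0.86\cdot\tail.
\]

An item is sold only if its column has an active entry, so $\Pr(j\in S)\ge1-K\sigma=0.98$. Let $\chi_j$ be the expected contribution of item $j$ to $\core$. Using the same clauses on $S$ shows that $\core(S)\ge\chi(S)$. Hence $\E[\core(S)]\ge0.98\cdot\core$.
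\end{proof}

\section{Proof of Lemma~\ref{lem:vcg}}\label{sec:vcg}

Fix $S\subseteq M$. Expected welfare may be infinite, so we subtract the tail values and work with
\[
w(N)=\E\Big[W_k(v_1,\dots,v_N;S)-\sum_{i=1}^Ny_i(S)\Big].
\]
The variable inside the expectation is integrable. It is bounded above by \eqref{eq:split}, since core values are bounded. In the other direction, the welfare is at least the largest $y_{ij}$ with $j\in S$, and the sum of the remaining tail values has finite expectation by Lemma~\ref{lem:cutoffs}.

\subsection{Step 1 -- From Revenue to Welfare}

\begin{lemma}\label{lem:telescope}
$\displaystyle \lvcg(S)=\frac{L\cdot w(k)-k\cdot w(L)}{L-k}$.
\end{lemma}

\begin{proof}
When $N$ bidders are admitted, the payments sum to $\sum_iW_k(v_{-i};S)-(N-1)W_k(v;S)$. This expression does not change if we subtract from each welfare term the tail values of its bidders, because each $y_i(S)$ is subtracted $N-1$ times and added $N-1$ times. Its expectation is therefore $N\cdot w(N-1)-(N-1)\cdot w(N)$. Averaging over $N$ gives
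\[
\lvcg(S)=\frac{kL}{L-k}\sum_{N=k+1}^L\Big(\frac{w(N-1)}{N-1}-\frac{w(N)}N\Big)
=\frac{kL}{L-k}\Big(\frac{w(k)}k-\frac{w(L)}L\Big).\qedhere
\]
\end{proof}

\subsection{Step 2 -- The Small Market}

We need an allocation that collects the base, the core, and almost all tail values of all $k$ bidders. A non-additive bidder may be unable to do two of these jobs at once. We therefore let the tail values decide who does which job.

\begin{lemma}\label{lem:small}
$w(k)\ge b(S)+0.95\cdot\core(S)-0.225\cdot\tail$.
\end{lemma}

\begin{proof}
With $k$ bidders, the limit on winners has no effect. Divide the bidders into $10n$ pairs. Call an entry $(i,j)$ with $j\in S$ \emph{served} if $y_{ij}$ is positive and strictly larger than every other tail value in column $j$ and in the two rows of the pair that contains $i$. Each pair and each column has at most one served entry. Note that $k\sigma=0.05$. By Lemma~\ref{lem:cutoffs}, the expected sum of the unserved tail values in $S$ is at most
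\begin{equation}\label{eq:unserved}
k\sum_js_j(2\rho+k\rho_j)\le k\rho\,(2\eta+k\sigma)=0.225\cdot\tail.
\end{equation}

From each pair, select the first bidder who has no served entry. The selection depends only on $y$. Conditioned on $y$, the core vectors of the $10n=2n+K$ selected bidders are therefore independent and have their original distribution.

Since $s_j\le\theta$, a core vector can be coupled with the values of a low bidder so that it is at least as large in every coordinate. By Lemma~\ref{lem:prices}, we can give clauses to the first $2n$ selected bidders so that the maximum $a_j$ of $\alpha_{ij}c_{ij}$ over these bidders has expectation at least $b_j$. Give the other $K$ selected bidders clauses that attain their surplus on $S$, and let $a'_j$ be the corresponding maximum. Put $\chi_j=\E[(a'_j-b_j)^+]$, so that $\chi(S)=\core(S)$. The vectors $a$, $a'$ and the matrix $y$ are mutually independent.

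Allocate each item $j\in S$ as follows.
\begin{itemize}
\item If column $j$ has a served entry $(i,j)$, give the item to bidder $i$. She receives nothing else, and her value is $b_j+y_{ij}$.
\item Otherwise, give it to a bidder who attains $a'_j$ if $a'_j>b_j$, and to a bidder who attains $a_j$ if not. Since $v\ge c$, its expected value under the recipient's clause, conditioned on $y$, is at least
\[
\E[a'_j\one(a'_j>b_j)]+\E[a_j]\Pr(a'_j\le b_j)\ge b_j+\chi_j.
\]
\end{itemize}
The first case has probability at most $ks_j\le0.05$. So the welfare minus the served tail values has expectation at least $b(S)+0.95\cdot\core(S)$. Subtracting \eqref{eq:unserved} proves the lemma.
\end{proof}

\subsection{Step 3 -- The Large Market}

\begin{lemma}\label{lem:large}
$w(L)\le b(S)+629\cdot\core(S)+675\cdot\tail$.
\end{lemma}

\begin{proof}
Let $S'$ be the set of light items in $S$, and let $C_N=\E[\sur(c_1,\dots,c_N;S')]$. We have $0=C_0\le\dots\le C_K\le\core(S)$. So there is an $N<K$ with $C_{N+1}-C_N\le\core(S)/K$. Let $\beta_j\ge0$ be the expected contribution of item $j\in S'$ to $C_N$. Then $\beta(S')\le\core(S)$. For a core vector $c$, define
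\[
h(c)=\max_{\alpha\in\A}\sum_{j\in S'}(\alpha_jc_j-b_j-\beta_j)^+,
\]
and let $\mu=\E[h(c)]$.

\paragraph{The mean of $h$.}
Add a bidder with vector $c$ to $N$ independent bidders. Give her a clause that attains $h(c)$, and let her take over the items whose term is positive. On each of these she contributes $\alpha_jc_j-b_j$ in place of an expected $\beta_j$. Therefore $\mu\le C_{N+1}-C_N\le\core(S)/K$.

\paragraph{The variance of $h$.}
Let $h_j$ be defined like $h$ with the $j$th term omitted. Then $h-h_j$ is non-negative and at most the $j$th term under a clause that attains $h$. These terms sum to $h$, and each is at most $\tau$ by Lemma~\ref{lem:cutoffs}. So $\sum_j(h-h_j)^2\le\tau h$. By Fact~\ref{fact:es} and $\tau\le\rho/\eta$,
\[
\Var(h)\le\tau\mu\le\frac{50\cdot\tail\cdot\core(S)}{K^2}.
\]

\paragraph{The welfare.}
Consider an allocation of $S$ among $L$ bidders whose set $Z$ of winners has size at most $k$. Suppose that bidder $i$ has clause $\alpha_i$ and receives item $j$. By \eqref{eq:split}, we have $\alpha_{ij}v_{ij}\le y_{ij}+b_j+(\alpha_{ij}c_{ij}-b_j)^+$. The last term is at most $\rho_j/\sigma$ if $j$ is heavy. It is at most $\beta_j+(\alpha_{ij}c_{ij}-b_j-\beta_j)^+$ if $j$ is light. Hence the welfare minus $\sum_iy_i(S)$ is at most
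\begin{equation}\label{eq:large}
b(S)+\frac\rho\sigma+\beta(S')+\sum_{i\in Z}h(c_i).
\end{equation}
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:cs}
\sum_{i\in Z}h(c_i)\le k\mu+\Big(k\sum_{i=1}^L(h(c_i)-\mu)^2\Big)^{1/2}.
\end{equation}
The right side does not depend on $Z$. As $k=2.5K$ and $L=5000k$, its expectation is at most
\[
k\mu+\sqrt{kL\cdot\Var(h)}\le2.5\cdot\core(S)+1250\sqrt{\tail\cdot\core(S)}.
\]
The last term is at most $625(\core(S)+\tail)$. Substituting in \eqref{eq:large}, with $\rho/\sigma=50\cdot\tail$ and $\beta(S')\le\core(S)$, proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:vcg}]
By Lemmas~\ref{lem:telescope}, \ref{lem:small} and~\ref{lem:large},
\[
\lvcg(S)=\frac{5000\,w(k)-w(L)}{4999}\ge b(S)+\frac{4121\cdot\core(S)-1800\cdot\tail}{4999}.
\]
This is at least $b(S)+0.82\cdot\core(S)-0.37\cdot\tail$.
\end{proof}

\section{Proof of Theorem~\ref{thm:lower}}\label{sec:lower}

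In both parts it suffices to bound the revenue of deterministic truthful auctions. In such an auction, once the other reports are fixed, a bidder's payment depends only on the bundle she receives. We call this payment the price of the bundle.

\subsection{Linearly Many Additional Bidders Are Needed}

The lotteries in the next proof are adapted from a two-item example of \cite{CMS15}.

\begin{theorem}
For every $n$, there is an instance with unit-demand bidders and i.i.d.\ regular items in which every universally truthful auction with at most $1.04n$ bidders earns less than $\rev(n)$.
\end{theorem}

\begin{proof}
Let $m$ be large, and let each item have the equal revenue distribution, $\Pr(v_j\ge p)=1/p$ for $p\ge1$.

In a deterministic truthful auction, fix a bidder and the other reports. Let $p_j$ be the lowest price of an attainable bundle that contains $j$. If $j$ is her best item in the bundle she receives, then she pays exactly $p_j$, and $v_j\ge p_j$. Each item thus accounts for an expected payment of at most $1$. So $N$ bidders pay at most $Nm$ in total.

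It remains to show that $\rev(n)>1.04nm$. Visit the $n$ bidders in turn, and show each of them $r=m-n$ unsold items. She may buy a fair lottery between any two of them for $2r$, or any one of them for $2r+Q$, where $Q\ge2r$. Let $Z_1\ge Z_2$ be her two highest values among these items. She pays at least
\[
2r\cdot\one(Z_1+Z_2>4r)+Q\cdot\one(Z_1-Z_2>2Q).
\]
The variable $1/Z_2$ is the second smallest of $r$ uniform variables. So $\E[Z_2]=r$, and as $r\to\infty$ the distribution of $r/Z_2$ converges to the one with density $ge^{-g}$. Given $Z_2$, the ratio $Z_1/Z_2$ has the equal revenue distribution.

The second term thus has expectation $\E[QZ_2/(Z_2+2Q)]$, which tends to $r/2$ as $Q\to\infty$. As $r\to\infty$, the probability that $Z_1+Z_2>4r$ tends to
\[
\int_0^{1/2}ge^{-g}\,dg+\int_{1/2}^\infty\frac{g}{4g-1}\,e^{-g}\,dg
\ge\big(1-1.5e^{-1/2}\big)+0.3e^{-1/2}>0.272.
\]
Here we applied Jensen's inequality to the convex function $g/(4g-1)$. For large $m$ and $Q$, each bidder therefore pays more than $1.043r>1.04m$ in expectation.
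\end{proof}

\subsection{No Bound Exists for General Submodular Valuations}

In the model of \cite{RW15,CZ17}, a bidder's type has one independent component for each item, taken from an arbitrary space. Her value for a bundle depends only on the components of the items in it.

We use a theorem of Hart and Nisan \cite{HN19}. For every $\epsilon>0$, there is a random vector $(z_1,z_2)\in[0,1]^2$ such that, for one additive bidder with these correlated values, selling separately earns less than an $\epsilon$-fraction of the optimal revenue.

\begin{theorem}
For every $N$, there is a distribution of monotone submodular valuations over three independent items in which every universally truthful auction with $N$ bidders earns less than $\rev(2)$. Moreover, the value of each single item has a regular distribution.
\end{theorem}

\begin{proof}
Scale an instance of \cite{HN19} so that selling separately earns at most $1/2$, while some truthful mechanism earns more than $8N$. Let this mechanism have allocation probabilities $a_1(z),a_2(z)$ and payment $P(z)$. Choose $H\ge1$ with $z_1+z_2\le H$ always. For every $p>0$,
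\[
\Pr(z_1+z_2\ge p)\le\Pr(z_1\ge p/2)+\Pr(z_2\ge p/2)\le1/p.
\]
So we can couple $z$ with a variable $x\in[1,H]$ such that $x\ge z_1+z_2$ and $\Pr(x\ge p)=1/p$ on $[1,H]$.

The components of items $1$ and $2$ are constant. The component of item $3$ is $(x,z_1,z_2)$. The value of a bundle $S$ is
\[
H|S|+\one(3\in S)\cdot\Big(x-\sum_{j\in S\cap\{1,2\}}(x-z_j)\Big).
\]
All marginal values are non-negative and non-increasing, so this function is monotone and submodular. The single items are worth $H$, $H$ and $H+x$, and these values are regular.

With two bidders, ask the first for her vector $z$. Give her $\{j,3\}$ with probability $a_j(z)/2$ for $j=1,2$, and give her $\{1,2\}$ otherwise. Charge her $2H+P(z)/2$. These bundles are worth $2H+z_j$ and $2H$, so her utility from any report is half of her utility in the original mechanism. Sell the remaining item to the second bidder for $H$. This auction is Bayesian truthful, so $\rev(2)>3H+4N$.

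In a deterministic truthful auction, fix a bidder and the other reports. Write the price of an attainable bundle $S$ as $H|S|+d_S$. If $3\notin S$, then $d_S\le0$. If $3\in S$, she receives $S$ only when $x\ge d_S$, and $d_S\Pr(x\ge d_S)\le1$. Four bundles contain item $3$, so the expected revenue from $N$ bidders is at most $3H+4N$.
\end{proof}

\appendix

\section{Unit-Demand and Matroid Bidders}\label{app:special}

\begin{corollary}
For unit-demand bidders and independent regular items, the deterministic VCG auction that sells at most $20n$ items to $10^5n$ bidders earns at least $\rev(n)$.
\end{corollary}

\begin{proof}
Fix the values. For a set $B$ of bidders, let $f(B)$ be the maximum weight of a matching of size at most $k$. Without the size limit, this function is submodular in $B$ \cite{Sha62}. The limit can be enforced by adding $(m-k)^+$ dummy bidders with the same very large value for every item, so $f$ is submodular too.

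The revenue from $B$ is $f(B)-\sum_{i\in B}(f(B)-f(B\setminus\{i\}))$. The revenue from $B'=B\cup\{\ell\}$ simplifies to $f(B)-\sum_{i\in B}(f(B')-f(B'\setminus\{i\}))$, which is at least as large by submodularity. So admitting all $L$ bidders earns at least $\lvcg(M)$, and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{corollary}
For bidders who are additive subject to a matroid, Theorem~\ref{thm:main} also holds with a variant of the limited VCG auction that runs in polynomial time, given an independence oracle, and is truthful in expectation.
\end{corollary}

\begin{proof}
Let $P$ be the independence polytope of the matroid. Draw $N$ as before, and run VCG over the fractional allocations $z$ of $S$ that satisfy
\[
z_i\in\lambda_iP\ \text{ for all }i,\qquad \sum_iz_{ij}\le1\ \text{ for all }j
\]
for some $\lambda\in[0,1]^N$ with $\sum_i\lambda_i\le k$. Maximizing $\sum_iz_i\cdot v_i$ is a linear program with a polynomial-time separation oracle. By Edmonds' matroid intersection theorem, $z$ can be written in polynomial time as a distribution over assignments of disjoint independent sets (see \cite{Sch03}). Under this distribution, bidder $i$ has expected value $z_i\cdot v_i$, whatever her type is. Hence truthful reporting maximizes her expected utility for all reports of the others.

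Define $w(N)$ using this fractional welfare. The proof of Lemma~\ref{lem:telescope} is unchanged. Lemma~\ref{lem:small} still holds because the welfare can only increase. In Lemma~\ref{lem:large}, apply the bounds for single entries with $\alpha_{ij}=1$, and sum them with weights $z_{ij}$. Since $z_i\in\lambda_iP$, this gives \eqref{eq:large} with $\sum_i\lambda_ih(c_i)$ as its last term. This term also satisfies \eqref{eq:cs}, because $\sum_i\lambda_i^2\le\sum_i\lambda_i\le k$. So Lemma~\ref{lem:vcg} holds for the variant, and the theorem follows as before.
\end{proof}

\end{document}
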